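\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bft{{\mathbf t}}\def\bfu{{\mathbf u}}
\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bfG{{\mathbf G}}
\def\calB{{\mathcal B}}\def\calE{{\mathcal E}}\def\calK{{\mathcal K}}
\def\calQ{{\mathcal Q}}\def\calT{{\mathcal T}}\def\calU{{\mathcal U}}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Value sets of polynomials in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-singular integral form of large degree $d$ represents $\gg Y^{1-\eps}$ integers in $[-Y,Y]$ as soon as it has $d^{100\eps^{-1}\log\log d}$ variables. The circle method needs exponentially many variables for this. We allow singularities, lower order terms and large coefficients, and the variables may be restricted to any set which is not too sparse. The proof combines congruences along lines with an entropy argument, each step of which essentially squares the saving from the step before.
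\end{abstract}

\maketitle

\section{Introduction}

An integer polynomial of degree $d$ maps the lattice points of size at most $P$ into an interval of length $O(P^d)$. If it has enough variables and is not too singular, one expects its values to fill a large part of this interval. For diagonal forms, statements of this kind are a basic ingredient in Waring's problem. For forms of no special shape they follow from the work of Birch \cite{Bir}, but only when the number of variables is exponential in $d$. In this paper we obtain an almost optimal number of values with an almost polynomial number of variables.

Let $F\in\Z[x_1,\ldots,x_n]$ have degree $d\geq 2$ and leading form $F_0$. Write $\Vert F\Vert$ for the largest modulus of a coefficient of $F$, and let $V^*\subset \A_\C^n$ be the variety
\begin{equation*}
\frac{\partial F_0}{\partial x_1}=\ldots=\frac{\partial F_0}{\partial x_n}=0.
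\end{equation*}
Thus $\dim V^*=0$ if $F_0$ is non-singular. For a finite set $\calE\subset\Z$ and $P\geq 2$ we put
\begin{equation*}
N(\calE;P)=\#\{\bfx\in\Z^n\cap[-P,P]^n: F(\bfx)\in\calE\}.
\end{equation*}
Our main theorem says that a set which is much smaller than $P^d$ receives a negligible share of the values.

\begin{theorem}\label{thm1}
There is an absolute constant $d_0$ with the following property. Let $d\geq d_0$ and $1/\log d\leq\eps<1$, and suppose that
\begin{equation}\label{hyp}
n-\dim V^*\geq d^{100\eps^{-1}\log\log d}.
\end{equation}
Then there is some $\delta=\delta(d,\eps)>0$ such that
\begin{equation}\label{concl}
N(\calE;P)\ll P^{n-\delta}
\end{equation}
for every set $\calE\subset\Z$ with $|\calE|\leq P^{(1-\eps)d}$. If $\Vert F\Vert\leq P^L$, the implied constant depends only on $n,d,\eps$ and $L$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $F$ and $\eps$ as in Theorem \ref{thm1}. Then the following statements hold, for some $\delta>0$.\par
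i) For large $Y$, the polynomial $F$ takes $\gg Y^{1-\eps}$ distinct values in $[-Y,Y]$ at integer points, and even at points with prime coordinates.\par
ii) All but $O(P^{n-\delta})$ of the integer points in $[-P,P]^n$ share their value with only $O(P^{n-(1-\eps)d})$ others.\par
iii) For all but $O(P^{2\eps d})$ primes $p\leq P^{d/2}$, the distribution of $F(\bfx)$ modulo $p$ on these points is within $O(P^{-\delta})$ of uniform in total variation.
\end{corollary}

With polynomially many variables we reach the exponent $d^{1-\theta}$, for any fixed $\theta>0$ and large $d$.

\begin{theorem}\label{thm2}
Let $d,k\geq 2$ be integers and suppose that $n-\dim V^*\geq d^k$. Put
\begin{equation*}
h=10^{-8k}d^{1-2^{-k}}.
\end{equation*}
Then (\ref{concl}) holds for all $\calE$ with $|\calE|\leq P^h$, with $\delta=\delta(d,k)>0$ and the same uniformity in $F$.
\end{theorem}

Some condition on the singular locus is needed, since a power of a quadratic form takes only $O(P^2)$ values. Also, Theorem \ref{thm1} cannot hold for $n<(1-\eps)d$. We expect that a linear function of $d$ would do in (\ref{hyp}). Our method falls short of a polynomial bound by the factor $\log\log d$ in the exponent. It does not give a positive proportion of the integers, and it does not decide whether a prescribed integer is represented.

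Erd\H{o}s and Mahler \cite{EM} found the order of magnitude of the number of integers represented by an irreducible binary form of degree at least three. For sums of $d$th powers, the method of diminishing ranges gives $\gg Y^{1-\eps}$ values with about $d\log(1/\eps)$ variables (see \cite{Vau}). For a general form, Birch's method shows that each value is taken $O(P^{n-d})$ times if
\begin{equation*}
n-\dim V^*>(d-1)2^d.
\end{equation*}
Questions on typical values need about half as many variables, as in the work of Destagnol and Sofos \cite{DS} on prime values. For the Hasse principle, Birch's condition was relaxed by Browning and Prendiville \cite{BP}, and recently to $n-\dim V^*\geq 2^{d+1}-3$ by Diao and Wurzinger \cite{DW}. These works give more precise information than ours. However, they rest on repeated differencing, and each step doubles the number of variables. We know of no earlier proof of the first assertion in Corollary \ref{cor} i) for all non-singular forms in subexponentially many variables. Over $\F_q(t)$, with $q$ large and characteristic exceeding $d$, Hase-Liu \cite{HL} has proved Birch's theorem for smooth hypersurfaces in quadratically many variables.

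Our proof uses no exponential sums. Suppose that $F$ often takes values in a small set. Then $F$ has unexpectedly few restrictions to a large family of affine subspaces. This follows from the congruence $g(t)\equiv g(t')$ modulo $t-t'$, which we use in the spirit of Gallagher's larger sieve \cite{Gal}. Each new dimension saves a factor of about $1-\eps$ in the exponent, relative to the number of coefficients. A contradiction needs a saving of order $1/d$, so this argument alone requires about $d^{\eps^{-1}\log d}$ variables.

The main new idea is to stop recording the restrictions themselves. We keep only a short label which confines their coefficients to few residue classes modulo most primes. Roughly speaking, if $b$ digits per coefficient suffice for the points of a parameter space, then $b^2/d$ digits per coefficient suffice for its lines. The ratio $b/d$ is thus squared, and $O(\log\log d)$ steps are enough.

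The new label is found by conditioning on a few random samples until two further samples are nearly independent. This device is known from work of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}. We pass from small mutual information to the avoidance of a rare event as in Tao's entropy decrement argument \cite{Tao}.

We write $[X]=\{1,\ldots,X\}$. A box is a product of intervals of integers, and its sides are the cardinalities of these intervals. The density of a subset $S$ of a box $\calB$ is $|S|/|\calB|$. When we say that $X$, $H$ or $P$ is large, we mean in terms of the degrees, dimensions and other fixed numerical parameters. The threshold never depends on the particular sets, boxes or polynomials.

In section 2 we count polynomials with many values in a small set. Section 3 contains the entropy argument, which is applied in section 4 to pass from points to lines. In section 5 we iterate this step for the restrictions of $F$. The results stated above are deduced in the last section.

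\section{Polynomials with values in a small set}

Let $d,m,J$ be positive integers and put $D=(d+1)^m$.

\begin{lemma}\label{lemcount}
Let $L>0$, let $X$ be a large integer, and let $\calE\subset\Z\cap[-X^L,X^L]$ satisfy $|\calE|\leq X^{J-1}$. Consider the polynomials $g\in\Z[t_1,\ldots,t_m]$ of degree at most $d$ such that $g(\bft)\in\calE$ for at least $X^{m-1/(2D)}$ vectors $\bft\in[X]^m$. Their number is
\begin{equation*}
\ll X^{m(d+1)+\binom{J+m}{m+1}}.
\end{equation*}
\end{lemma}

\begin{proof}
A grid is a family of numbers $\tau_{a,i}\in[X]$, where $1\leq a\leq m$ and $0\leq i\leq d$. We call it proper if $\tau_{a,0},\ldots,\tau_{a,d}$ are distinct for each $a$. For $I=(i_1,\ldots,i_m)\in\{0,\ldots,d\}^m$ put
\begin{equation*}
|I|=i_1+\ldots+i_m,\qquad \tau_I=(\tau_{1,i_1},\ldots,\tau_{m,i_m}).
\end{equation*}
Let $Q_I$ be the least common multiple of the $|I|$ differences $\tau_{a,i_a}-\tau_{a,i}$ with $1\leq a\leq m$ and $0\leq i<i_a$. We call an array $(y_I)\in\calE^D$ admissible for the grid if it has the following two properties.\par
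a) If $I'$ arises from $I$ by lowering $i_a$ to $i$, then $y_I\equiv y_{I'}$ modulo $\tau_{a,i_a}-\tau_{a,i}$.\par
b) For each $I$, at most $1+X^{J-|I|}$ elements of $\calE$ are congruent to $y_I$ modulo $Q_I$.

Choose the entries of an admissible array in lexicographic order. By a), the earlier entries determine $y_I$ modulo $Q_I$. By b), there are then at most $1+X^{J-|I|}$ possibilities for $y_I$. Since
\begin{equation*}
\sum_I\max(J-|I|,0)\leq\sum_{l=0}^{J-1}\binom{l+m}{m}=\binom{J+m}{m+1},
\end{equation*}
each grid has at most $2^DX^{\binom{J+m}{m+1}}$ admissible arrays. There are $X^{m(d+1)}$ grids, and $g$ is determined by its values on a proper grid. It therefore suffices to find, for each $g$ in the lemma, a proper grid for which the array $y_I=g(\tau_I)$ is admissible.

Fix $g$ and choose the $\tau_{a,i}$ independently and uniformly. Property a) always holds. We apply Jensen's inequality with exponent $d+1$ once in each of the $m$ coordinates, as in the count of complete partite hypergraphs \cite{Erd}. This shows that all the $y_I$ lie in $\calE$ with probability at least
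\begin{equation*}
(X^{-1/(2D)})^D=X^{-1/2}.
\end{equation*}
The grid fails to be proper with probability $O(X^{-1})$.

Now fix $I$ and condition on a value of $\tau_I$ for which $y_I\in\calE$. The $|I|$ numbers $\tau_{a,i}$ with $i<i_a$ are still independent and uniform. If $y\in\calE$ and $y\neq y_I$, then $y-y_I$ has $X^{o(1)}$ divisors. Hence $Q_I$ divides $y-y_I$ with probability at most $X^{-|I|+o(1)}$, and the expected number of such $y$ is at most $X^{J-1-|I|+o(1)}$. By Markov's inequality, b) fails at $I$ with probability at most $X^{-1+o(1)}$. For large $X$ the sum of all the failure probabilities is less than $X^{-1/2}$, so a suitable grid exists.
\end{proof}

\section{A lemma from information theory}

We write $\Ent$ for Shannon entropy and refer to \cite[Chapter 2]{CT} for its basic properties. Let $\nu$ and $\pi$ be probability measures on a finite set, with relative entropy $\mathrm{D}(\nu\Vert\pi)$, and let $\Omega$ be an event. Relative entropy does not increase on passing to the partition into $\Omega$ and its complement. Since this partition has entropy at most $\log 2$, we have
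\begin{equation}\label{rare}
\nu(\Omega)\log\frac{1}{\pi(\Omega)}\leq \mathrm{D}(\nu\Vert\pi)+\log 2.
\end{equation}

Let $H\geq 2$ and $A,B\geq 0$. Let $\calK$ and $\calQ$ be sets with $|\calK|\leq H^B$ and $|\calQ|\leq H$. Suppose that for each $k\in\calK$ and $q\in\calQ$ we are given a set $W(k,q)$ with at most $H^A$ elements.

\begin{lemma}\label{lement}
Let $T$ be a positive integer and $E>0$. Let $Z_1,\ldots,Z_{T+1}$ be exchangeable random variables with values in $\calK$. Then there are an index $0\leq j<T$ and sets $W^*(\sigma,q)$, for $\sigma\in\calK^j$ and $q\in\calQ$, with
\begin{equation*}
|W^*(\sigma,q)|\leq H^{2A+E+1}
\end{equation*}
and with the following property. For $\sigma=(Z_1,\ldots,Z_j)$, the probability that
\begin{equation}\label{bad}
W(Z_{j+1},q)\cap W(Z_{j+2},q)\not\subset W^*(\sigma,q)\quad\mbox{for some }q\in\calQ
\end{equation}
is at most
\begin{equation*}
\frac{1}{E}\left(\frac{B}{T}+\frac{\log 2}{\log H}\right).
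\end{equation*}
\end{lemma}

\begin{proof}
Put $e_j=\Ent(Z_{j+1}\mid Z_1,\ldots,Z_j)$. We have $e_0\leq B\log H$ and $e_T\geq 0$, so there is some $0\leq j<T$ with
\begin{equation*}
e_j-e_{j+1}\leq T^{-1}B\log H.
\end{equation*}
By exchangeability, $Z_{j+1}$ and $Z_{j+2}$ have the same law $\mu_\sigma$ given $\sigma$, and $e_j-e_{j+1}$ is their mutual information given $\sigma$. Let $\nu$ be the law of $(\sigma,Z_{j+1},Z_{j+2})$. Let $\pi$ be the law of $(\sigma,k,k')$, where $k$ and $k'$ are drawn independently from $\mu_\sigma$. Then $\mathrm{D}(\nu\Vert\pi)=e_j-e_{j+1}$.

For $\sigma$ of probability zero we let $W^*(\sigma,q)$ be empty. Otherwise define
\begin{equation*}
\omega_{\sigma,q}(y)=\mu_\sigma\{k:y\in W(k,q)\},
\end{equation*}
and let $W^*(\sigma,q)$ be the set of $y$ with $\omega_{\sigma,q}(y)>H^{-A-E-1}$. Its size is as stated, because $\sum_y\omega_{\sigma,q}(y)\leq H^A$.

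Fix $\sigma$, $k$ and $q$, and draw $k'$ from $\mu_\sigma$. The probability that $W(k',q)$ meets $W(k,q)\setminus W^*(\sigma,q)$ is at most $H^AH^{-A-E-1}$. Summing over $q$, we see that the event (\ref{bad}) has $\pi$-measure at most $H^{-E}$. The lemma now follows from (\ref{rare}).
\end{proof}

\section{From points to lines}

Let $H$ be a large integer. From now on $\calQ$ is the set of primes in $(H^{1/4},H^{1/2}]$, and $w$ is the probability measure on $\calQ$ with $w(q)$ proportional to $1/q$. By Mertens' theorem the sum of $1/q$ over $\calQ$ tends to $\log 2$, and hence
\begin{equation}\label{weight}
w(q)\leq 2/q.
\end{equation}

Let $\bfG:\Z^s\rightarrow\Z^R$ be given by integer polynomials of degree at most $d$, and let $S\subset\Z^s$ be finite. A \emph{description of $\bfG$ on $S$ of type $(A,B,\eta)$} consists of a map $\kappa:S\rightarrow\calK$ and of sets $W(k,q)\subset\F_q^R$, for $k\in\calK$ and $q\in\calQ$. We require that
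\begin{equation*}
|\calK|\leq H^B,\qquad |W(k,q)|\leq H^A,
\end{equation*}
and that every $\bfz\in S$ satisfies
\begin{equation}\label{desc}
w\{q:\bfG(\bfz)\bmod q\notin W(\kappa(\bfz),q)\}\leq\eta.
\end{equation}
We call the primes in (\ref{desc}) exceptional for $\bfz$. A description remains valid if $A$, $B$ or $\eta$ is increased.

Our first lemma shows that independent polynomials have no short description.

\begin{lemma}\label{lemshort}
Suppose that the Jacobian matrix of $\bfG$ has rank $R\geq 5$ over $\Q(\bfz)$, and that the coefficients of $\bfG$ are bounded by a fixed power of $H$. Let $S$ have density at least $H^{-1/8}$ in a box $\calB$ with sides at least $H$. If $H$ is large, then $\bfG$ has no description on $S$ of type $(R/10,R/10,1/2)$.
\end{lemma}

\begin{proof}
Suppose that there is one, and let $\Delta(\bfz)$ be a non-zero $R\times R$ minor of the Jacobian matrix. Only $O(1)$ primes in $\calQ$ divide all the coefficients of $\Delta$, and they have total weight $o(1)$. Averaging (\ref{desc}) over $S$, we find some other prime $q\in\calQ$ which is not exceptional for at least a third of the points of $S$. At these points $\bfG$ takes at most $H^{R/5}$ values modulo $q$.

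Fix such a value, and fix modulo $q$ the $s-R$ variables which do not correspond to the columns of the minor. The solutions in the remaining variables with $\Delta\neq 0$ are isolated, so by B\'ezout's theorem there are at most $d^R$ of them. Moreover $\Delta$ has $O(q^{s-1})$ zeros in $\F_q^s$. A third of $S$ therefore lies in
\begin{equation*}
\ll H^{R/5}q^{s-R}+q^{s-1}\ll q^sH^{-1/4}
\end{equation*}
residue classes. Each class contains at most $2^sq^{-s}|\calB|$ points of $\calB$. Thus $S$ has density $O(H^{-1/4})$, which is a contradiction.
\end{proof}

Next we consider the restriction of $\bfG$ to a line. Write
\begin{equation*}
\bfG(\bfz+t\bfu)=\sum_{i=0}^d t^i\bfG^{(i)}(\bfz,\bfu),
\end{equation*}
and let $\bfG'=(\bfG^{(0)},\ldots,\bfG^{(d)})$. This is a map from $\Z^{2s}$ to $\Z^{(d+1)R}$, again of degree at most $d$. The point of the next lemma is that the number of components grows by the factor $d+1$, while $B$ grows only by a factor $T$ which we are free to choose.

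\begin{lemma}\label{lemstep}
Fix $A\geq 0$, $B>0$, $\eta>0$ and a positive integer $T$, and let $H$ be large. Let $U$ be any positive integer, and let $S$ have density $\alpha\geq H^{-1/8}$ in a box $\calB\subset\Z^s$ with sides at least $UH^2$. Suppose that $\bfG$ has a description on $S$ of type $(A,B,\eta)$. Then there is a set $S'$ of density at least $\alpha/8$ in $\calB\times[U]^s$ on which $\bfG'$ has a description of type $(A',BT,20\eta)$, where
\begin{equation*}
A'=(d+1)\left(2A+2+\frac{12B}{\eta^2T}\right).
\end{equation*}
\end{lemma}

\begin{proof}
We refer to the elements $\ell=(\bfz,\bfu)$ of $\calB\times[U]^s$ as lines, and put
\begin{equation*}
\ell(t)=\bfz+t\bfu,\qquad \calT_\ell=\{t\in[H]:\ell(t)\in S\}.
\end{equation*}
The coordinates of $t\bfu$ are at most $UH$. For fixed $t$ and $\bfu$, the proportion of $\bfz\in\calB$ with $\ell(t)\in S$ is therefore at least $\alpha-s/H\geq 3\alpha/4$. Call $\ell$ rich if $|\calT_\ell|\geq\alpha H/2$. It follows that the rich lines have density at least $\alpha/4$.

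Choose a rich line $\ell$ uniformly at random, and then choose $t_1,\ldots,t_{T+1}$ independently and uniformly from $\calT_\ell$. The variables $Z_i=\kappa(\ell(t_i))$ are exchangeable. We apply Lemma \ref{lement} with
\begin{equation*}
E=\frac{12B}{\eta^2T},
\end{equation*}
and obtain $j$, $\sigma=(Z_1,\ldots,Z_j)$ and sets $W^*(\sigma,q)\subset\F_q^R$. Given $\ell$ and $\sigma$, call a pair $(t,t')\in\calT_\ell^2$ bad if
\begin{equation*}
W(\kappa(\ell(t)),q)\cap W(\kappa(\ell(t')),q)\not\subset W^*(\sigma,q)\quad\mbox{for some }q\in\calQ.
\end{equation*}
For large $H$ we have
\begin{equation}\label{badprob}
\Pr\big((t_{j+1},t_{j+2})\mbox{ is bad}\big)\leq\frac{2B}{ET}=\frac{\eta^2}{6}.
\end{equation}

We now keep $\ell$ and $\sigma$, and draw a pair in a different way. Choose $q$ according to $w$ and, independently, choose $t$ uniformly from $\calT_\ell$. Then choose $t'$ uniformly from
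\begin{equation*}
C=\{v\in\calT_\ell:v\equiv t\bmod q\}.
\end{equation*}
Given $\ell$, $\sigma$ and $q$, each of $t$ and $t'$ is uniform on $\calT_\ell$. Call $C$ small if $|C|<\eta|\calT_\ell|/q$. We claim that each of the following events has probability at most $\eta$.\par
i) The prime $q$ is exceptional for $\ell(t)$.\par
ii) The prime $q$ is exceptional for $\ell(t')$.\par
iii) The class $C$ is small.\par
iv) The class $C$ is not small, and $t=t'$.\par
v) The class $C$ is not small, $t\neq t'$, and $(t,t')$ is bad.

For i) and ii) this follows from (\ref{desc}). For iii) it holds because there are at most $q$ classes. The probability of iv) is at most $2H^{1/2}/(\eta\alpha H)$, which tends to zero. For v), fix $\ell$, $\sigma$ and distinct $v,v'\in\calT_\ell$. At most three primes of $\calQ$ divide $v-v'$. By (\ref{weight}), the probability that $(t,t')=(v,v')$ and $C$ is not small is at most
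\begin{equation*}
\sum_{\substack{q\in\calQ\\ q\mid v-v'}}\frac{2}{q}\cdot\frac{1}{|\calT_\ell|}\cdot\frac{q}{\eta|\calT_\ell|}\leq\frac{6}{\eta|\calT_\ell|^2}.
\end{equation*}
This is $6/\eta$ times the conditional probability that $(t_{j+1},t_{j+2})=(v,v')$. Hence the claim for v) follows from (\ref{badprob}).

If none of the five events occurs, then the common reduction of $\bfG(\ell(t))$ and $\bfG(\ell(t'))$ modulo $q$ lies in $W^*(\sigma,q)$. Thus
\begin{equation}\label{hit}
\Pr\big(\bfG(\ell(t))\bmod q\notin W^*(\sigma,q)\big)\leq 5\eta.
\end{equation}
Call $(\ell,\sigma,q)$ good if $\bfG(\ell(t))\bmod q$ lies in $W^*(\sigma,q)$ for at least half of the $t\in\calT_\ell$. By (\ref{hit}), the triple fails to be good with probability at most $10\eta$. For at least half of the rich lines, the conditional probability of failure is therefore at most $20\eta$. Let $S'$ be the set of these lines. It has density at least $\alpha/8$. Since $q$ is independent of $(\ell,\sigma)$, we can choose for each $\ell\in S'$ a value $\kappa'(\ell)\in\calK^j$ with
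\begin{equation*}
w\{q:(\ell,\kappa'(\ell),q)\mbox{ is not good}\}\leq 20\eta.
\end{equation*}
Note that $|\calK^j|\leq H^{BT}$.

Finally, consider the polynomials in $\F_q[t]^R$ of degree at most $d$ which take values in $W^*(\sigma,q)$ at $d+1$ or more points of $\F_q$. Let $W'(\sigma,q)$ be the set of their coefficient vectors. By interpolation,
\begin{equation*}
|W'(\sigma,q)|\leq(q|W^*(\sigma,q)|)^{d+1}\leq H^{(d+1)(2A+E+2)}=H^{A'}.
\end{equation*}
If $(\ell,\sigma,q)$ is good, then at least $\alpha H/4$ integers $t\in[H]$ give a value in $W^*(\sigma,q)$. A residue class modulo $q$ contains at most $2H^{3/4}$ of them, so they occupy at least $H^{1/8}/8\geq d+1$ classes. Hence $\bfG'(\ell)\bmod q$ lies in $W'(\sigma,q)$, and $\kappa'$ and $W'$ form the required description.
\end{proof}

\section{Restrictions to linear spaces}

Fix a positive integer $m$, and let $j\geq 0$. We introduce vectors $\bfy_{a,I}$ of $n$ variables each, for $0\leq a\leq m$ and $I\subset\{1,\ldots,j\}$, and write $\bfy$ for the whole family. With $t_0=1$, consider
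\begin{equation}\label{restr}
F\Big(\sum_{a=0}^m\sum_{I}t_a\Big(\prod_{i\in I}r_i\Big)\bfy_{a,I}\Big)
\end{equation}
as a polynomial in $t_1,\ldots,t_m$ and $r_1,\ldots,r_j$. Let $\calU_e$ be the space of complex polynomials of total degree at most $e$ in $t_1,\ldots,t_m$ and of degree at most $e$ in each $r_i$. Then (\ref{restr}) lies in $\calU_d$, which has dimension
\begin{equation*}
R_j=\binom{d+m}{m}(d+1)^j.
\end{equation*}
Let $\bfG_j(\bfy)$ be the vector of its $R_j$ coefficients. Thus $\bfG_0$ records the restriction of $F$ to an affine subspace, and $\bfG_{j+1}=\bfG_j'$ in the notation of the last section.

We first check that the components of $\bfG_j$ are independent. The proof uses Birch's device of intersecting with a diagonal; see \cite[section 3]{Bir}, and \cite[section 4]{Sch} for a version with two groups of variables.

\begin{lemma}\label{lemjac}
If $n-\dim V^*\geq d^{m+j}$, then the Jacobian matrix of $\bfG_j$ has rank $R_j$ over $\Q(\bfy)$.
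\end{lemma}

\begin{proof}
The homogeneous part of degree $(d-1)R_j$ of an $R_j\times R_j$ minor is the corresponding minor for $F_0$. We may therefore assume that $F=F_0$.

Identify $\bfy$ with the argument $\bfx\in\calU_1^n$ of $F$ in (\ref{restr}), and put $s=n\dim\calU_1$. The differential of the map $\bfx\mapsto F(\bfx)\in\calU_d$ has image
\begin{equation*}
\sum_{i=1}^n\partial_iF(\bfx)\,\calU_1.
\end{equation*}
Every monomial in $\calU_e$ is a product of $e$ monomials in $\calU_1$. It is thus enough to find some $\bfx$ for which the $\partial_iF(\bfx)$ span $\calU_{d-1}$.

For a non-zero linear form $\lambda$ on $\calU_{d-1}$, consider the cone
\begin{equation*}
V_\lambda=\{\bfx\in\calU_1^n:\lambda(\partial_iF(\bfx))=0\mbox{ for }1\leq i\leq n\}.
\end{equation*}
By polarisation, the powers $u^{d-1}$ with $u\in\calU_1$ span $\calU_{d-1}$. Choose $u$ with $\lambda(u^{d-1})\neq 0$. For $\bfa\in\C^n$ we have $\lambda(\partial_iF(u\bfa))=\lambda(u^{d-1})\partial_iF(\bfa)$. Hence $V_\lambda$ meets the $n$-dimensional space $u\C^n$ in a copy of $V^*$. Every component of $V_\lambda$ contains the origin, so the affine dimension theorem gives
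\begin{equation*}
\dim V_\lambda\leq s-(n-\dim V^*)\leq s-d^{m+j}.
\end{equation*}
The form $\lambda$ matters only up to scalars, and
\begin{equation*}
\dim\calU_{d-1}=\binom{d-1+m}{m}d^j\leq d^{m+j}.
\end{equation*}
The union of all the $V_\lambda$ therefore has dimension at most $s-1$. Any $\bfx$ outside this union has the required property.
\end{proof}

We can now iterate Lemma \ref{lemstep}. For a positive integer $M$ we put
\begin{equation}\label{defb}
\Lambda=1000^{M+1},\qquad b=\frac{d^{1-2^{-M}}}{2\Lambda},
\end{equation}
and we assume that
\begin{equation}\label{assume}
R_0\geq 40\cdot 2^M\quad\mbox{and}\quad n-\dim V^*\geq d^{m+M}.
\end{equation}

\begin{lemma}\label{lemiter}
Assume (\ref{assume}). Let $H$ be large, and let $\Vert F\Vert$ be bounded by a fixed power of $H$. Let $S$ have density at least $H^{-1/9}$ in a box in $\Z^{n(m+1)}$ with sides at least $H^{2M+1}$. Then
\begin{equation*}
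|\bfG_0(S)|>H^{bR_0}.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose not. For $0\leq j\leq M$ define
\begin{equation*}
a_j=\frac{2^j-1}{10\cdot 2^M},\qquad b_j=\frac{d^{1-2^{j-M}}}{2\Lambda},\qquad \eta_j=\frac{20^{j-M}}{2}.
\end{equation*}
Then $b_0=b$, $b_{j+1}=2\Lambda b_j^2/d$ and $b_M=1/(2\Lambda)$. Let $j_0\leq M$ be the least index with $b_{j_0}\leq 1/10$.

We claim that for $0\leq j\leq j_0$ there is a set $S_j$, of density at least $8^{-j}H^{-1/9}$ in a box with sides at least $H^{2(M-j)+1}$, on which $\bfG_j$ has a description of type
\begin{equation*}
(a_jR_j,\,b_jR_j,\,\eta_j).
\end{equation*}
All these densities exceed $H^{-1/8}$ for large $H$.

For $j=0$ take $S_0=S$ and $\kappa=\bfG_0$, and let $W(k,q)$ consist of the reduction of $k$. Suppose that the claim holds for some $j<j_0$. We apply Lemma \ref{lemstep} with
\begin{equation*}
U=H^{2(M-j)-1},\qquad T=\lceil\Lambda b_j\rceil.
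\end{equation*}
Since $b_j>1/10$, we have $T\leq 2\Lambda b_j$, and so
\begin{equation*}
b_jR_jT\leq 2\Lambda b_j^2R_j=db_{j+1}R_j\leq b_{j+1}R_{j+1}.
\end{equation*}
Moreover $20\eta_j=\eta_{j+1}$, and (\ref{assume}) gives
\begin{align*}
\frac{A'}{R_{j+1}}&=2a_j+\frac{2}{R_j}+\frac{12b_j}{\eta_j^2T}
\leq 2a_j+\frac{1}{20\cdot 2^M}+\frac{48\cdot 400^M}{\Lambda}\\
&\leq 2a_j+\frac{1}{10\cdot 2^M}=a_{j+1}.
\end{align*}
This proves the claim.

We have $a_{j_0}\leq 1/10$, $b_{j_0}\leq 1/10$ and $\eta_{j_0}\leq 1/2$. In view of Lemma \ref{lemjac}, the description of $\bfG_{j_0}$ on $S_{j_0}$ contradicts Lemma \ref{lemshort}.
\end{proof}

\section{Conclusions}

It remains to compare the upper bound of Lemma \ref{lemcount} with the lower bound of Lemma \ref{lemiter}.

\begin{lemma}\label{lemfinal}
Let $m,M,J$ be positive integers and $0<\gamma\leq 1/4$. Assume (\ref{assume}), let $b$ be given by (\ref{defb}), and suppose that
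\begin{equation}\label{crit}
\frac{2M+1}{\gamma}\left(1+\frac{1}{R_0}\binom{J+m}{m+1}\right)\leq b.
\end{equation}
Put $\delta=\gamma/(10(2M+1)(d+1)^m)$. If $\Vert F\Vert\leq P^L$ and $|\calE|\leq P^{(1-2\gamma)(J-1)}$, then
\begin{equation*}
N(\calE;P)\ll P^{n-\delta},
\end{equation*}
where the implied constant depends only on $n,d,m,M,J,\gamma$ and $L$.
\end{lemma}

\begin{proof}
Suppose that $P$ is large and $N(\calE;P)\geq P^{n-\delta}$. We discard the elements of $\calE$ which are not values of $F$ on $[-P,P]^n$. The remaining ones are bounded by a fixed power of $P$. Put
\begin{equation*}
H=\lfloor P^{\gamma/(2M+1)}\rfloor,\qquad X=\lceil P^{1-2\gamma}\rceil.
\end{equation*}
Let $\calB$ be the box of integer vectors $\bfy=(\bfy_0,\ldots,\bfy_m)$ with $\bfy_0\in[-P,P]^n$ and $\bfy_1,\ldots,\bfy_m\in[H^{2M+1}]^n$. The vector $\bfG_0(\bfy)$ lists the coefficients of
\begin{equation*}
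g_\bfy(\bft)=F(\bfy_0+t_1\bfy_1+\ldots+t_m\bfy_m).
\end{equation*}

For $\bft\in[X]^m$ the shift $t_1\bfy_1+\ldots+t_m\bfy_m$ has size $O(P^{1-\gamma})$. For fixed $\bft$ and $\bfy_1,\ldots,\bfy_m$, we thus have $g_\bfy(\bft)\in\calE$ for at least
\begin{equation*}
P^{n-\delta}-O(P^{n-\gamma})\gg P^{n-\delta}
\end{equation*}
values of $\bfy_0$. Hence there is a set $S\subset\calB$ of density $\gg P^{-\delta}$ such that, for each $\bfy\in S$, we have $g_\bfy(\bft)\in\calE$ for $\gg P^{-\delta}X^m$ vectors $\bft\in[X]^m$.

By the choice of $\delta$, both $H^{-1/9}$ and $X^{-1/(2(d+1)^m)}$ are $o(P^{-\delta})$. So Lemmas \ref{lemcount} and \ref{lemiter} apply. Counting the monomials $1$, $t_a^i$ for $1\leq i\leq d$, and $t_1t_a$ for $a\geq 2$, we see that $m(d+1)\leq R_0$. With $K=R_0+\binom{J+m}{m+1}$, condition (\ref{crit}) now gives
\begin{equation*}
P^K\ll H^{bR_0}<|\bfG_0(S)|\ll X^K\ll P^{(1-2\gamma)K}.
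\end{equation*}
This is impossible for large $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We choose
\begin{equation*}
\gamma=\eps/4,\quad J=\lceil(1-\eps/2)d\rceil+1,\quad M=\lceil\log_2\log_2d\rceil,\quad m=\lceil 64M/\eps\rceil.
\end{equation*}
Then $(1-2\gamma)(J-1)\geq(1-\eps)d$. Since $\eps\geq 1/\log d$, for $d\geq d_0$ we have $m\leq d$ and $J\leq(1-\eps/4)d$. We also have $R_0\geq d\geq 40\cdot 2^M$ and
\begin{equation*}
m+M\leq 66M/\eps\leq 100\eps^{-1}\log\log d.
\end{equation*}
Thus (\ref{assume}) follows from (\ref{hyp}).

For $1\leq i\leq m$ we have $(J+i)/(d+i)\leq 1-\eps/8$. Therefore
\begin{equation*}
\frac{1}{R_0}\binom{J+m}{m+1}=\frac{J}{m+1}\prod_{i=1}^m\frac{J+i}{d+i}\leq de^{-\eps m/8}\leq de^{-8M}.
\end{equation*}
The choice of $M$ gives $1/\eps\leq 2^M$ and $d^{2^{-M}}\leq 2$, so that $b\geq d/(4\Lambda)$. Hence (\ref{crit}) holds as soon as
\begin{equation*}
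16000\,(2M+1)\,2000^M\,(d^{-1}+e^{-8M})\leq 1.
\end{equation*}
This is true for large $d$, because $e^8>2000$ and $2000^M$ is bounded by a fixed power of $\log d$. The theorem follows from Lemma \ref{lemfinal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Each value of $F$ is taken $O(P^{n-1})$ times, uniformly in the coefficients. This settles the case $h\leq 1/2$. Suppose now that $h>1/2$, so that $d>10^{8k}/2$. We choose
\begin{equation*}
\gamma=1/4,\quad J=\lceil 2h\rceil+1,\quad M=k-1,\quad m=1.
\end{equation*}
Then $R_0=d+1$, condition (\ref{assume}) holds, and $(1-2\gamma)(J-1)\geq h$. Since $J\leq 6h$, we have
\begin{equation*}
\frac{1}{R_0}\binom{J+1}{2}\leq\frac{36h^2}{d}=36\cdot 10^{-16k}d^{1-2^{-M}}.
\end{equation*}
Furthermore $d^{1-2^{-M}}\geq d^{1/2}>10^{4k}/\sqrt 2$. The left hand side of (\ref{crit}) is therefore at most
\begin{equation*}
12k\cdot 10^{-4k}d^{1-2^{-M}}\leq\tfrac12\cdot 10^{-3k}d^{1-2^{-M}}=b,
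\end{equation*}
and Lemma \ref{lemfinal} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For i), take $P=cY^{1/d}$, with $c>0$ so small that $|F|\leq Y$ on $[-P,P]^n$. Let $\calE$ be the set of values at the points of this cube with prime coordinates. Then $N(\calE;P)\gg(P/\log P)^n$, and Theorem \ref{thm1} forces $|\calE|>P^{(1-\eps)d}$ for large $P$.

For ii), let $\calE$ be the set of values taken more than $3^nP^{n-(1-\eps)d}$ times in the cube. Then $|\calE|\leq P^{(1-\eps)d}$, so $N(\calE;P)\ll P^{n-\delta}$.

For iii), keep the set $\calE$ from ii). Put $\rho(a)=N(\{a\};P)$ for $a\notin\calE$ and $\rho(a)=0$ for $a\in\calE$, and let $\Sigma=\sum_a\rho(a)$. The function $\rho$ is supported on an interval of length $O(P^d)$. The large sieve inequality \cite{Mtg} gives
\begin{equation*}
\sum_{p\leq P^{d/2}}p\sum_{c\bmod p}\Big|\sum_{a\equiv c\bmod p}\rho(a)-\frac{\Sigma}{p}\Big|^2\ll P^d\sum_a\rho(a)^2\ll P^{2n+\eps d}.
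\end{equation*}
By Cauchy's inequality, all but $O(P^{\eps d+2\delta})$ of these primes satisfy
\begin{equation*}
\sum_{c\bmod p}\Big|\sum_{a\equiv c\bmod p}\rho(a)-\frac{\Sigma}{p}\Big|\leq P^{n-\delta}.
\end{equation*}
We have $2\delta\leq 1\leq\eps d$, and only $O(P^{n-\delta})$ points were left out in the definition of $\rho$. This proves iii).
\end{proof}

\end{document}
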